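\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pf}{\noindent\textbf{Proof : }}

\begin{document}

\title{The localization transition of kernel and distance matrices on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the matrix with entries $K(X_b-X_{b'})/n$, where $X_1,\dots,X_n$ are independent and uniform on the circle and the Fourier coefficients of $K$ decay like $|q|^{-a}$ for some $a>1$. Euclidean distance matrices and periodic Mat\'ern kernels are examples. We find the local law of the eigenvalues at every frequency $j$ with $1\ll j\ll n$. Below $\sqrt n$ the eigenvalues form rigid pairs. At the scale $\sqrt n$ they converge to a point process that depends on a single parameter. Above $\sqrt n$ they converge to a Poisson process, and each eigenvector is concentrated on a number of consecutive sample points of exact order $(n/j)^2$. Perturbation bounds for such matrices stop before $\sqrt n$, and transfer matrices are not available for general $a$.
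\end{abstract}

\section{Introduction}

\subsection{The model}

Matrices whose entries are a fixed function of pairs of random points appear in kernel PCA, in Gaussian process regression and in the physics of amorphous media. M\'ezard, Parisi and Zee (1999) named them Euclidean random matrices. Their global spectrum was studied by Koltchinskii and Gin\'e (2000) and Bordenave (2008). Much less is known about individual eigenvalues and eigenvectors of large index, since the $n^2$ entries depend on only $n$ independent variables.

Vershik (2004) asked for the spectral statistics of such matrices when the function is a distance. Bogomolny, Bohigas and Schmit (2003) proposed an answer based on perturbative computations and simulations. The first $\sqrt n$ eigenvectors should resemble those of the underlying integral operator. In dimension one, the $j$-th eigenvector should then localize on about $(n/j)^2$ points. Their computation of this length uses a three-term recursion which is particular to the kernel $|x-y|$ on an interval.

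Our goal is to prove that this transition takes place for kernels with no such recursion, and to identify the local eigenvalue statistics across it. Let $X_1,\dots,X_n$ be independent and uniform on $\mathbb{R}/2\pi\mathbb{Z}$, and set
\[
K_n=\frac1n\big(K(X_b-X_{b'})\big)_{b,b'\le n},\qquad K(x)=\sum_{q\in\mathbb{Z}}\lambda_qe^{iqx},\qquad \lambda_q\sim|q|^{-a}.
\]

\subsection{The spectrum near a given frequency}

To each positive eigenvalue $\widehat\lambda$ of $K_n$ we attach the empirical frequency $\widehat\omega=\widehat\lambda^{-1/a}$. For an integer $j=j_n$ we study the point process
\[
\Xi_n=\sum_{\widehat\omega}\delta_{\widehat\omega-j}.
\]
For the integral operator, the corresponding set tends to $\mathbb{Z}$ with each point counted twice. Point processes carry the vague topology.

\subsection{Interpolation and the inverse matrix}

The entries of $K_n$ do not decay with distance, so it is better to work with an inverse. We identify $L^2$ of the uniform law with $\ell^2(\mathbb{Z})$, and sequences with diagonal operators. Let $Sf=n^{-1/2}(f(X_b))_{b\le n}$. Then $S^*S=I+V$ in the sense of forms, where
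\[
V_{qq'}=\frac1n\sum_be^{-i(q-q')X_b}\quad(q\ne q'),\qquad V_{qq}=0 .
\]
Put $A=(|q/j|^a)_q$ and define a real symmetric $n\times n$ matrix by
\[
\langle H^\circ u,u\rangle=\min\{\langle Af,f\rangle: Sf=u\}.
\]
A function $f$ is the minimizer for $u=Sf$ exactly when $Af=S^*v$ for some $v$, and then $v=H^\circ u$. Hence
\begin{equation}\label{res}
(H^\circ-\mu)^{-1}=S\big(A-\mu(I+V)\big)^{-1}S^*,\qquad \mu\notin[0,\infty).
\end{equation}
We will see that $H^\circ$ may replace $(j^aK_n)^{-1}$. The problem then concerns a fractional Laplacian in a weak random potential, at energy $1$.

\subsection{Assumptions}

\textbf{Assumption on the kernel.} The $\lambda_q$ are real, nonzero and even in $q$. For some $a>1$ and $\kappa>0$,
\begin{equation}\label{H}
\lambda_q=|q|^{-a}\big(1+O(|q|^{-1-\kappa})\big).
\end{equation}
This covers the periodic Mat\'ern kernels $\lambda_q=(c^2+q^2)^{-a/2}$ of every smoothness. Up to a constant factor it also covers the powers $|2\sin(x/2)|^\alpha$, $0<\alpha<2$, of the Euclidean distance between points of the unit circle. Their coefficients are proportional to $\Gamma(|q|-\alpha/2)/\Gamma(|q|+1+\alpha/2)$, so that $a=1+\alpha$.

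\medskip
\noindent\textbf{Assumption on the frequency.} We assume that $j\to\infty$ and $j/n\to0$, and we write $\sigma_n=j/(a\sqrt n)$.

\section{Asymptotic results}

\subsection{Rigid and critical regimes}

We first describe the limit at the transition.

\begin{definition}
Let $\xi_r$ $(r\ge1)$ and $\zeta_r$ $(r\in\mathbb{Z})$ be independent standard complex Gaussian variables, with $\xi_0=0$ and $\xi_{-r}=\overline{\xi}_r$. For $\sigma\ge0$ set
\[
\mathcal{D}^\sigma_N=\begin{pmatrix} r\delta_{rr'}-\sigma\xi_{r-r'} & -\sigma\zeta_{r+r'}\\ -\sigma\overline\zeta_{r+r'} & r\delta_{rr'}-\sigma\xi_{r'-r}\end{pmatrix}_{|r|,|r'|\le N}.
\]
\end{definition}

These matrices are the Fourier sections of a Dirac operator on the circle with a white noise potential.

\begin{theorem}\label{T1}
The eigenvalues of $\mathcal{D}_N^\sigma$ converge almost surely, as $N\to\infty$, to a point process $\Xi^\sigma$. If $\sigma_n\to\sigma\in[0,\infty)$, then $\Xi_n$ converges in law to $\Xi^\sigma$ translated by $2\pi\sigma^2\cot(\pi/a)$.

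Besides, for all $t_0,\beta>0$ there is an $N$ such that, for large $n$ and with probability at least $1-\beta$, every unit eigenvector with $|\widehat\omega-j|\le t_0$ is within distance $\beta$ of the span of the vectors $Se^{iq\cdot}$, $\big||q|-j\big|\le N$. If $\sigma=0$ and $t_0<1$, one may take $N=0$.
\end{theorem}

For $\sigma=0$ the limit is the doubled lattice and the $j$-th eigenspace is estimated consistently. For any finite $\sigma$ the eigenvectors are still spread over a positive fraction of the sample.

\subsection{Poisson statistics and localization}

The next two statements are our main results.

\begin{theorem}\label{T2}
If $j/\sqrt n\to\infty$, then $\Xi_n$ converges in law to the Poisson process of intensity $2$ on $\mathbb{R}$.
\end{theorem}

\begin{theorem}\label{T3}
Assume that $j/\sqrt n\to\infty$. For all $t_0,\beta>0$ there is a constant $D$ such that the following holds for large $n$ with probability at least $1-\beta$. Every unit eigenvector with $|\widehat\omega-j|\le t_0$ is within distance $\beta$ of a vector which is supported by at most $D(n/j)^2$ consecutive sample points and whose entries are bounded by $Dj/n$.
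\end{theorem}

The bound on the entries shows that $(n/j)^2$ is the exact order of the localization length. No rate is imposed on $j/\sqrt n\to\infty$ or on $j/n\to0$, and there is no averaging over $j$. Since $(n/j)^2=o(n)$, the Cauchy--Schwarz inequality gives a consequence for kernel PCA.

\begin{corollary}
If $j/\sqrt n\to\infty$, the unit eigenvectors $u$ with $|\widehat\omega-j|\le t_0$ satisfy $\sup_{\|f\|_\infty\le1}|\langle u,Sf\rangle|\to0$ in probability. In particular they are asymptotically orthogonal to every sampled Fourier mode.
\end{corollary}

\subsection{Comparison with existing results - Conclusion}

Koltchinskii and Gin\'e (2000) obtain limit laws at a fixed index. Growing indices are reached by relative perturbation theory, as in Jirak and Wahl (2023) and, for kernel matrices, Stankewitz and Wahl (2026). Under (\ref{H}), the condition of the latter paper reads $j^2\log j\le cn/\log n$, which lies in the case $\sigma=0$ of Theorem \ref{T1}. We take from this literature the device of weighting the perturbation by the square root of the resolvent and bounding it by Bernstein's inequality; see Cardot, Mas and Sarda (2007) and Crambes and Mas (2013). When $\sigma>0$ the weighted perturbation is no longer small, and we apply the device to one band of frequencies at a time.

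For Schr\"odinger operators on the line, critical limits were found by Kritchevski, Valk\'o and Vir\'ag (2012), and the whole transition for a white noise potential by Dumaz and Labb\'e (2023, 2024). These works rest on a second order equation, which our model has when $a=2$. We use that case as a reference model, through the weak disorder expansion of Pastur and Figotin (1992) and a relative phase argument in the manner of Killip and Stoiciu (2009). For lattice operators with power-law hopping and an independent diagonal potential, localization at all disorders was recently proved by Jiang and Shi (2026). Our disorder lies in the positions and affects every entry.

Proposition \ref{msa} follows the multiscale scheme of Fr\"ohlich and Spencer (1983), with a fixed ratio of scales as in Germinet and Klein (2001). Deriving a Poisson limit from independent blocks goes back to Molchanov (1981) and Minami (1996). The usual estimates of Wegner and Minami rely on averaging over a diagonal entry, which is not possible here. We replace them by a dilation of the sample and by two inductions started at the critical scale.

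To our knowledge, Theorems \ref{T2} and \ref{T3} are the first results of this kind for Euclidean random matrices in the high density regime which do not reduce to a recursion. We do not treat $j\asymp n$, non-uniform designs or higher dimensions, and we give no rate for the tails of the eigenvectors.

\section{Mathematical derivations}

The constants $c,C$ depend only on the kernel unless otherwise stated. Norms are Euclidean or operator norms. We often use the following standard consequence of the Riesz formula. Let $X,X'$ be Hermitian with $\|(X-i)^{-1}-(X'-i)^{-1}\|\le\eta$. Consider, in a bounded interval, a cluster of eigenvalues of $X$ at distance $d\gg\eta$ from the others. Then $X'$ has a cluster of the same size within $O(\eta)$ of it. For a single eigenvalue and $d\le1$, the unit eigenvectors differ by $O(\eta/d)$.

\subsection{Preliminary material}

\begin{lemma}\label{bern}
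For a nonnegative sequence $w\in\ell^2(\mathbb{Z})$ and $x>0$,
\[
\PP(\|wVw\|>x)\le C\,\frac{\tr w^2}{\|w\|^2}\exp\Big(-\frac{cnx^2}{\tr w^2\,(\|w\|^2+x)}\Big).
\]
\end{lemma}

\pf Consider independent centered Hermitian matrices bounded by $L$, whose variances have a sum dominated by $\Sigma$. By Theorem 7.3.1 of Tropp (2015), the norm of their sum exceeds $x\ge\|\Sigma\|^{1/2}+L/3$ with probability at most $8(\tr\Sigma/\|\Sigma\|)\exp(-x^2/(2\|\Sigma\|+2Lx/3))$. Now $wVw$ is the average of the $\psi_b\psi_b^*-w^2$, where $\psi_b=(w_qe^{-iqX_b})_q$. Apply the inequality to finite sections, with $L=\tr w^2/n$ and $\Sigma=Lw^2$. For smaller $x$ the claim is trivial.

\begin{lemma}\label{red}
With probability tending to one,
\[
\|j^aK_n(1+j^aK_n)^{-1}-(1+H^\circ)^{-1}\|=o(1/j).
\]
\end{lemma}

\pf Take $j'=n/\log^2n$, $w_q=(1+|q/j'|^a)^{-1/2}$ and $x=1/2$ in Lemma \ref{bern}. We get $I\le2S^*S+(j/j')^aA$, hence $I+A\le C(\log j)^{2a}(A+S^*S)$. Let $A'=(j^{-a}/\lambda_q)_q$. By (\ref{H}), $|A'-A|\le Cj^{-1-\min(\kappa,a-1)}(I+A)$. Thus $A'-A$ has relative form bound $o(1/j)$ with respect to $A+S^*S$. The two matrices in the statement are $S(A'+S^*S)^{-1}S^*$ and $S(A+S^*S)^{-1}S^*$, and $\|S(A+S^*S)^{-1/2}\|\le1$. A Neumann series concludes.

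\medskip
By Weyl's inequality we may now replace the $\widehat\omega$ by the numbers $j\mu^{1/a}$, where $\mu$ runs over the spectrum of $H^\circ$. These numbers do not depend on $j$. Moreover an eigenvector of $K_n$ with $|\widehat\omega-j|\le t_0$ has all but $o(1)$ of its spectral mass for $H^\circ$ within $o(1/j)$ of $(\widehat\omega/j)^a$.

\medskip
\noindent\textbf{A circle of random length.} Fix $\rho\ge1$ and let $\gamma_1,\dots,\gamma_m$ be independent standard exponential variables. Place points $x_1,\dots,x_m$ on a circle so that the gap before $x_b$ has length $\gamma_b/\rho$. Define
\[
\langle H_mu,u\rangle=\rho\min\Big\{\int\big||\partial|^{a/2}f\big|^2: f(x_b)=u_b\Big\},\qquad \ell=\frac m\rho,\qquad R=\frac m{\rho^2}.
\]
The normalized gaps are independent of their sum, so scaling gives
\begin{equation}\label{dil}
H_m=e^YH^\circ,\qquad Y=(1-a)\log\Big(\frac1m\sum_b\gamma_b\Big).
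\end{equation}
Here $Y$ is independent of $H^\circ$, which is built with $n=m$ and the real number $j=\ell/2\pi$, the sample being listed cyclically from $X_1$. Thus $\rho=n/2\pi j$ and $R=(2\pi a\sigma_n)^2$. Theorems \ref{T2} and \ref{T3} concern the limit $R,\rho\to\infty$, conditionally on $Y=0$.

Let $\NN(I)$ be the number of eigenvalues of $H_m$ whose logarithm lies in $I$, and write $\E\NN(I)=\ell\int_Ip_m$. Any subfamily of eigenvalues selected by a rule depending only on $H^\circ$ has a density $\widetilde p\le p_m$, defined in the same way.

\begin{lemma}\label{flat}
For any such subfamily,
\[
\widetilde p(y)+m^{-1/2}|\widetilde p\,'(y)|\le C\sqrt m\int_{|h|\le a/\sqrt m}p_m(y+h)\,dh .
\]
\end{lemma}

\pf By (\ref{dil}) it suffices to check the same inequality for the density of $Y$. The density $\phi(z)$ of $Y/(1-a)$ is proportional to $\exp(m(z-e^z))$. Put $u=\sqrt m|e^z-1|$, so that $m^{-1/2}|\phi'|=u\phi$. For $h\sqrt m\in[1/2,1]$, a direct computation gives $\phi(z-h\,\mathrm{sgn}\,z)\ge e^{u/4-1}\phi(z)\ge c(1+u)\phi(z)$. Integrate over $h$.

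\medskip
The sites $1,\dots,m$ form a cycle. For an arc $B$ of sites, the gaps $(\gamma_b)_{b\in B}$ define a smaller circle and a matrix $H_B$, with parameters $\ell_B,R_B$. It has the law of $H_{|B|}$, and disjoint arcs give independent matrices. The \emph{core} of $B$ consists of the sites within $|B|/16$ of its midpoint, and its \emph{exterior} of the sites of $B$ farther than $|B|/4$ from the midpoint. We write
\[
G_B(\mu)=(H_B-\mu)^{-1},\qquad \Gamma_B(\mu)=\|1_{\rm core}G_B(\mu)1_{\rm ext}\|,
\]
and we drop $B$ when $B=\{1,\dots,m\}$.

Set $W=\max(\rho,\log^2m)$, $\theta=(\rho/W)^a$ and $T_B=(1+H_B/\theta)^{-1}$, extended by zero outside $B$. The notation $x\prec y$ means $x\le(\log R)^Cy$, and $R$ is always large when we use it. Since $m=R\rho^2$, we have $W/\rho\prec1$. With $\tau=(1+\mu/\theta)^{-1}$,
\begin{equation}\label{TG}
(T_B-\tau)^{-1}=-(1+\mu/\theta)\big(1+(\theta+\mu)G_B(\mu)\big)\quad\text{on }B.
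\end{equation}
Let $\Omega$ be the event that $|\sum(\gamma_b-1)|\le c_0W$ on every run of at most $4W$ consecutive sites, where $c_0$ is a small constant. For large $m$, $\PP(\Omega^c)\le m^{-10}$.

\begin{lemma}\label{loc}
On $\Omega$, the following holds for arcs with $|B|\ge100W$.

(i) If $Z,Z'$ are at distance $d$ in the cycle $B$, then $\|1_ZT_B1_{Z'}\|\prec(\rho/d)^a$. For a function $\chi$ on this cycle, $\|[T_B,\chi]\|\prec\rho\,\mathrm{Lip}\,\chi$.

(ii) If $Z\subset B$ is at distance $d$ from the ends of $B$, then $\|(T-T_B)1_Z\|\prec(\rho/d)^a$.

(iii) If $|\mu-1|\le1/2$ and $(T-\tau)u=v$, then
\[
\|1_{{\rm core}(B)}u\|\prec(1+\|G_B(\mu)\|)\big(\|1_Bv\|+\ell_B^{-a}\|u\|\big)+\ell_B^{-1}\Gamma_B(\mu)\|1_Bu\|.
\]
The same is true when the ambient cycle is itself obtained by closing such an arc.
\end{lemma}

\pf Let $g$ be the kernel of $(1+|\partial|^a)^{-1}$ on the line and $\langle x\rangle=1+|x|$. After subtracting a smooth bump equal to $1$ near the origin, split the symbol into dyadic pieces. The piece at frequency $2^k$ has a kernel bounded by $C_p2^{k-|k|a}\langle2^kx\rangle^{-p}$ for every $p$, with an extra factor $2^k$ for the derivative. Summing over $k\in\mathbb{Z}$ and using $a>1$,
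\[
\sup_{[x,x+2]}|g|+\int_x^{x+2}|g'|\le C\langle x\rangle^{-1-a}.
\]
The periodization $g_B$ obeys the same bound in the distance of the circle.

Rescale so that the gaps are $\gamma_b/W$, which turns $H_B$ into $H_B/\theta$. Let $\nu=W^{-1}\sum\delta_{x_b}-dx$. A run in any of the cycles considered is a union of boundedly many runs of the original one. So on $\Omega$ we have $|\nu(J)|\le Cc_0$ for intervals of length at most $2$. Integration by parts on such intervals gives
\[
\Big|\int g_B(x-z)g_B(z-y)\,\nu(dz)\Big|\le Cc_0\langle x-y\rangle^{-1-a}.
\]
The measure $|\nu|$ is locally bounded. Hence $\mathcal{K}f=g_B*(f\nu)$ is bounded, and $\|\mathcal{K}^2\|\le Cc_0\le1/2$, both for the supremum norm and for the supremum norm with weight $\langle\cdot-y\rangle^{1+a}$. As in (\ref{res}), $(T_B)_{bb'}=W^{-1}\Phi_B(x_b,x_{b'})$, where $\Phi_B(\cdot,y)=(1+\mathcal{K})^{-1}g_B(\cdot-y)$. Therefore
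\begin{equation}\label{dec}
|(T_B)_{bb'}|\le CW^{-1}\big(1+\mathrm{dist}(b,b')/W\big)^{-1-a},
\end{equation}
and Schur's test gives (i).

For (ii), let $y=x_{b'}$ with $b'\in Z$. If $z$ is within $cd/W$ of $y$ and $x$ lies in the interval covered by $B$, the two periodizations of $g$ at $x-z$ differ by $O((W/d)^{1+a})$. For the other $z$, $\Phi(z,y)=O((W/d)^{1+a})$. So the restriction of $\Phi(\cdot,y)$ solves the equation of $\Phi_B(\cdot,y)$ up to a uniform error of this order. The entries of $(T-T_B)1_Z$ are thus $O(W^{-1}(W/d)^{1+a})$. Use this for distances below $d$, use (\ref{dec}) above $d$, and apply Schur's test.

For (iii), let $\chi$ equal $1$ within $|B|/3$ of the midpoint and $0$ beyond $2|B|/5$, with $\mathrm{Lip}\,\chi\le C/|B|$. Then
\[
(T_B-\tau)\chi u=\chi v+[T_B,\chi]u+\chi(T_B-T)u .
\]
The commutator has norm $\prec\ell_B^{-1}$, and its rows outside the exterior have norm $\prec\ell_B^{-a}$. Conclude with (ii) and (\ref{TG}).

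\subsection{Proofs of the main results}

We begin at the critical scale. Write $r=|q|-j$, let $P_N$ be the projection on the modes $|r|\le N$, and set
\[
\mathcal{H}=\frac ja(H^\circ-1),\quad U=\frac jaV,\quad s_n=2\pi\sigma_n^2\cot\frac\pi a,\quad \mathcal{D}_{n,N}=P_N(r+s_n-U)P_N .
\]
Let $\mathcal{G}_N=(\mathcal{D}_{n,N}-i)^{-1}P_N$ and $N_*=\lfloor j^{1/10}\rfloor$.

\begin{proposition}\label{elim}
Assume that $\sigma_n$ is bounded, and let constants depend on the bound. For $N\le N'\le N_*$ and every $p$, with probability at least $1-C_pN^{-p}$,
\[
\|\mathcal{G}_{N'}-\mathcal{G}_N\|+\|(\mathcal{H}-i)^{-1}-S\mathcal{G}_NS^*\|\le CN^{-1/4}.
\]
\end{proposition}

\pf Let $\mu=1+ai/j$. By (\ref{res}), $(\mathcal{H}-i)^{-1}=\mu^{-1}S(d-U)^{-1}S^*$ with $d_q=\frac ja(|q/j|^a/\mu-1)$. For $|q|\le2j$ we have $|d_q|\asymp\langle r\rangle$ and $d_q=r-i+O(\langle r\rangle^2/j)$. For $|q|>2j$ we have $|d_q|\asymp j|q/j|^a$. We compare $(d-U)^{-1}$ with $\mathcal{G}_N$ in two cases:

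(A) $N=N_*$, with $d$ as above, on all modes;

(B) $N<N'\le\min(2N,N_*)$, with $d=r+s_n-i$, on the modes $|r|\le N'$.

\noindent The Proposition follows by summing along $N,2N,4N,\dots$ We may assume $N$ large.

Let $P=P_N$, let $Q$ project on the remaining modes, and put $\eta=N^{1/20}$ and $w=(|d|+\eta)^{-1/2}$. Then $\tr w^2\le C\log N$. By Lemma \ref{bern}, outside an event of probability $C_pN^{-p}$,
\begin{equation}\label{three}
\|wUw\|\le1/4,\qquad\|QwUwQ\|\le N^{-2/5},\qquad\|PVP\|\le1/N .
\end{equation}
The Schur complement of $d-U$ on $P$ is $P(d-U)P-\Sigma$, where $\Sigma=PUQ(Q(d-U)Q)^{-1}QUP$. By (\ref{three}), $\|w(\Sigma-\Sigma_0)w\|\le CN^{-2/5}$ for $\Sigma_0=PUQd^{-1}UP$. With $\psi(x)=\sum_{k\in Q}e^{ikx}/d_k$,
\[
(\Sigma_0)_{qq'}=\sigma_n^2\psi(0)(I+V)_{qq'}+\frac{\sigma_n^2}n\sum_{b\ne b'}h(X_b,X_{b'}),\quad h(x,y)=e^{-iqx+iq'y}\psi(x-y).
\]
The function $h$ has mean zero in each variable, because $q,q'\notin Q$. For such functions and $p\ge2$, the Rosenthal inequality for $U$-statistics (Gin\'e, Lata{\l}a and Zinn, 2000) bounds the $L^p$ norm of the double sum by
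\[
C_p\Big(n\sup_x\big(\|h(x,\cdot)\|_2+\|h(\cdot,x)\|_2\big)+n^{2/p}\|h\|_\infty\Big).
\]
Here $\|\psi\|_2\le CN^{-1/2}$ and $\|\psi\|_\infty\le C\log N$. So with the required probability the second term of $(\Sigma_0)_{qq'}$ is at most $N^{-2/5}$ for all $q,q'$.

In case (B), pairing $r$ with $-r$ gives $\psi(0)=O(1/N)$. In case (A), replacing $\mu$ by $1$ changes $\psi(0)$ by $O(1/N)$. What remains is a Riemann sum with a symmetric excision around each pole, hence
\[
\psi(0)=a\ \mathrm{p.v.}\!\int_{\mathbb{R}}\frac{dx}{|x|^a-1}+O\Big(\frac1N+\frac Nj\Big)=-2\pi\cot\frac\pi a+O(1/N).
\]
In both cases the Schur complement is $\mathcal{D}_{n,N}-i+\mathcal{E}$, with $\|w\mathcal{E}w\|\le CN^{-2/5}\log N\le N^{-1/3}$.

The first bound in (\ref{three}) gives $\|w^{-1}(\mathcal{D}_{n,N}-i\eta)^{-1}w^{-1}\|\le4$. Using the resolvent identity twice and $\|\mathcal{G}_N\|\le1$, we get $\|w^{-1}\mathcal{G}_Nw^{-1}\|\le C\eta$. Consequently the $PP$ block of $w^{-1}(d-U)^{-1}w^{-1}$ is $w^{-1}\mathcal{G}_Nw^{-1}+O(\eta^2N^{-1/3})$, and its other blocks are $O(\eta)$. Finally $\|w\|\le\eta^{-1/2}$ and $\|wQ\|\le CN^{-1/2}$, and by (\ref{three}) the same bounds hold for $Sw$ and $SwQ$ up to a constant. The error is $O(\eta N^{-1/3})$ as required.

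\medskip
\noindent\textbf{Proof of Theorem \ref{T1} : }Index the modes as $q=\pm(j+r)$. By the central limit theorem, $\mathcal{D}_{n,N}-s_n$ converges in law to $\mathcal{D}^\sigma_N$, jointly for finitely many $N$, and $SP_N$ is asymptotically an isometry. The first bound of Proposition \ref{elim} passes to the limit. By the Borel--Cantelli lemma, the resolvents of $\mathcal{D}_N^\sigma$, extended by zero, converge almost surely in norm to a compact normal operator. Its nonzero eigenvalues define $\Xi^\sigma$. The second bound then gives the convergence of the spectrum of $\mathcal{H}$. An eigenvalue $t=O(1)$ corresponds to $\widehat\omega-j=t+o(1)$.

If $\mathcal{H}u=tu$, then $u=(t-i)(\mathcal{H}-i)^{-1}u$, so that
\begin{equation}\label{trig}
\|u-Sf\|\le C\langle t\rangle N^{-1/4}\quad\text{for some }f=P_Nf\text{ with }\|f\|\le C\langle t\rangle .
\end{equation}
By Lemma \ref{red} this holds up to $o(1)$ for the eigenvectors of $K_n$. If $\sigma=0$ then $\mathcal{D}_{n,N}$ tends to the diagonal matrix $r$, which gives the last assertion.

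\medskip
The next Proposition provides the starting point of three inductions.

\begin{proposition}\label{init}
Let $\rho\to\infty$ with $m/\rho^2\to R\ge a^2$. With constants independent of $R$:

(i) $\limsup\ \sup_{|y|\le2/\rho}|p_m(y)-1/\pi a|\le CR^{-1/2}$;

(ii) $\limsup\PP(\Gamma(1)>\ell e^{-cR})\le C/R$;

(iii) $\NN=\NN([-2/\ell,2/\ell])$ satisfies $\limsup\PP(\NN\ge k+2)\le C^{k+1}/k!$ for all $k$, and $\limsup\E\NN^2\le C$.
\end{proposition}

\pf \emph{The density.} The operator $\mathcal{G}_N$ has rank $4N+2$. By Proposition \ref{elim}, $\mathcal{H}$ has more than $4N+2$ eigenvalues in $[-5,5]$ with probability at most $C_pN^{-p}$ for $N\le N_*$. It never has more than $m$. So this number has bounded moments of all orders, and the same is true of $\NN$. By Theorem \ref{T1}, the expectations $\E\sum(1-|\widehat\omega-j'|)_+$ have a common limit, uniformly over the integers $|j'-j|\le\sqrt j$.

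This limit is $2$. Indeed, the number of $\widehat\omega<j$ is the negative index of the form $d^0-U$, where $d^0=\frac ja(A-1)$. Lemma \ref{bern} gives $\pm U\le(|d^0|+j^{1/4})/4$ outside an event of probability $O(j^{-p})$. The index is then $2j+O(j^{1/4})$. Apply this at $j\pm\sqrt j$ and sum over $j'$.

Now $\ell p_m(y)=\E\sum\varphi(\widehat\omega)$, where $\varphi(\omega)$ is the density of $Y$ at $y-a\log(\omega/j)$. This function is unimodal, has height $O(\sqrt m)$ and integral $(1+o(1))j/a$. It is exponentially small for $|\omega-j|>\sqrt j/2$. Comparing it with its piecewise linear interpolant gives $\ell p_m(y)=(2+o(1))j/a+O(\sqrt m)$, which is (i).

\emph{Reduction to $a=2$.} Let $\mathcal{H}$ be built with the integer $\lfloor j\rfloor$. Up to a factor tending to $1$, $\ell(H_m-1)/2\pi a$ equals $\mathcal{H}-t$, where $t$ is independent of $\mathcal{H}$. Along a subsequence, the density of $t$ converges to a Gaussian density of variance $(a-1)^2\sigma^2$. For $Z$ the core or the exterior, $P_NS^*1_ZSP_N$ converges jointly with $\mathcal{D}_{n,N}$, and the limit involves only a uniformly rotated arc. So for almost every fixed $t$, Proposition \ref{elim} shows that the pair
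\[
\big(\text{spectrum of }\mathcal{H}-s_n-t,\ \ \|1_{\rm core}(\mathcal{H}-s_n-t)^{-1}1_{\rm ext}\|\big)
\]
has a limit law $\mathcal{P}_\sigma(t)$ which does not depend on $a$. Replacing $\lfloor j\rfloor$ by $\lfloor j\rfloor+1$ shows that $\mathcal{P}_\sigma$ has period $1$. As $\sigma\ge1/2\pi$, the Gaussian density reduced modulo $1$ lies between two positive constants. Hence the limit law for the exponent $a$ is at most $C$ times the limit law for the exponent $2$ with the same $\sigma$. It is therefore enough to prove (ii), and the tail bound in (iii) for any window $[-C/\ell,C/\ell]$, when $a=2$. The second moment bound follows by uniform integrability.

\emph{The case $a=2$.} Interpolants are piecewise linear. The equation $(H_mu)_b=\mu u_b$ says that $f'$ jumps by $-\mu f/\rho$ at $x_b$. Extend $(x_b)$ to a Poisson process on the half-line, and write $F=(f,f')=|F|(\sin\vartheta,\cos\vartheta)$. For $|\mu-1|\le C/\ell$, expanding the jumps to second order shows that $\vartheta$ and $\log|F|$ have drifts
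\begin{gather*}
1+(\mu-1)\sin^2\vartheta+\rho^{-1}\sin^3\vartheta\cos\vartheta+O(\rho^{-2}),\\
(1-\mu)\sin\vartheta\cos\vartheta+\rho^{-1}\big(\tfrac12\sin^2\vartheta-\sin^2\vartheta\cos^2\vartheta\big)+O(\rho^{-2}).
\end{gather*}
Their martingale parts have variance $O(1/\rho)$ per unit length. For a trigonometric polynomial $\psi$ of mean zero, It\^o's formula applied to a primitive shows that $\sup_{x\le2\ell}|\int_0^x\psi(\vartheta)|$ stays bounded in $L^2$ as $\rho\to\infty$. Therefore, uniformly in $x\le2\ell$ and in $\vartheta(0)$,
\begin{equation}\label{pru}
\log\frac{|F(x)|}{|F(0)|}=\frac x{8\rho}+\mathcal{M}_x+o_{\PP}(1),\qquad \E[\vartheta(x)-\vartheta(0)]=\frac{1+\mu}2x+o(1),
\end{equation}
where $\mathcal{M}$ is a martingale with $\E\mathcal{M}_{2\ell}^2\le CR$.

Let $M(x,y)\in SL_2(\mathbb{R})$ be the transfer matrix. Apply (\ref{pru}) and Doob's inequality to two basis solutions started at each point of a grid of mesh $\ell/1000$, and use $\|M^{-1}\|=\|M\|$. With probability $1-C/R-o(1)$ we get
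\[
\big|\log\|M(x,y)\|-(y-x)/8\rho\big|\le R/400\qquad(0\le x\le y\le2\ell).
\]
Put $M_-=M(x-d,x)$ and $M_+=M(x,x+d)$. Inserting between them the projections on $F(x)$ and on its orthogonal gives
\[
\|M_+M_-\|\,|F(x)|\le\|M_-\|\,|F(x+d)|+\|M_+\|\,|F(x-d)| .
\]
Let $u=G(1)v$, with $v$ a real unit vector carried by the exterior. For $x$ in the core and $d\in[\ell/10,\ell/8]$, the equation holds on $[x-d,x+d]$ with probability tending to one. Averaging over $d$ yields $|F(x)|^2\le Ce^{-cR}\ell^{-1}\int|F|^2$. With probability tending to one every unit interval contains at least $\rho/2$ points, and then $\int|F|^2\le C\rho^{-1}(\|u\|^2+\langle H_mu,u\rangle)$. Summing over the core gives $\Gamma(1)\le Ce^{-cR}(1+\|G(1)\|)$. By (i), $\PP(\|G(1)\|>\ell R)\le C/R$. This proves (ii).

Let $\mu<\mu'$ be the ends of the window, and let $\Delta$ be the difference of the two phases started from $0$. Deleting one row and column of $H_m$ gives the Dirichlet problem. By interlacing and Sturm's theorem, $\NN\le\lfloor\Delta/\pi\rfloor+2$, with $\Delta$ evaluated at the length of the circle. The process $\Delta$ never crosses a multiple of $\pi$ downwards, and its jumps are $O(1/\rho)$. By (\ref{pru}) and Markov's inequality, given the past at one upward crossing, the next one occurs within distance $x\ell\le2\ell$ with probability at most $Cx+o(1)$. In the limit, the waiting times thus dominate independent variables with density at most $C$. So $k$ crossings occur before $2\ell$ with probability at most $(2C)^k/k!+o(1)$, which proves (iii).

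\begin{proposition}\label{dos}
For $R$ and $\rho$ large enough, $p_m\le1$ on $[-1/\rho,1/\rho]$. Moreover $p_m(0)\to1/\pi a$ as $R,\rho\to\infty$.
\end{proposition}

\pf Let $\mathcal{I}_R=\{|y|\le(1+R^{-1/4})/\rho\}$. Take an arc $B$ with $m'=\lceil m/2\rceil$ sites, and assume that $p_{m'}\le1$ on $\mathcal{I}_{R_B}$. We show that
\begin{equation}\label{step}
|p_m-p_{m'}|\le CR^{-1/8}\quad\text{on }\mathcal{I}_R .
\end{equation}
These errors are summable over dyadic scales. Starting from Proposition \ref{init}(i) on a range $[R_1,3R_1]$, with $R_1$ as large as we wish, both claims follow.

Let $0\le\chi\le1$ be supported in the middle half of $B$, with $\sum\chi^2\ge cm$ and $\mathrm{Lip}\,\chi\le C/m$. On $\Omega$, $\|\chi T-T_B\chi\|\prec1/\ell$. Let $I$ have length $R^{1/4}/\ell$, and let $I^+\subset\mathcal{I}_{R_B}$ be its enlargement by $R^{1/8}/\ell$. Write $\Pi,\Pi_B$ for the spectral projections in the logarithmic variable. A unit eigenvector $u$ in the range of $\Pi(I)$ satisfies $\|(T_B-\tau)\chi u\|\prec1/\ell$, hence
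\[
\|\chi u\|^2\le\|\Pi_B(I^+)\chi u\|^2+R^{-1/5}.
\]
Summing over $u$ gives $\tr\chi^2\Pi(I)\le\tr\chi^2\Pi_B(I^+)+R^{-1/5}\NN(I)$. By cyclic invariance, the expectations of the two traces are $\rho^{-1}\sum\chi^2$ times $\int_Ip_m$ and $\int_{I^+}p_{m'}$. The event $\Omega^c$ contributes at most $m^{-9}$. The roles of $H_m$ and $H_B$ can be exchanged. So the averages of $p_m$ and $p_{m'}$ over $I$ differ by $O(R^{-1/8})$.

The margin between $\mathcal{I}_R$ and $\mathcal{I}_{R_B}$ is much larger than $m^{-1/2}=R^{-1/2}/\rho$. Lemma \ref{flat} therefore bounds both derivatives by $C\sqrt m$ on $\mathcal{I}_R$. Both functions oscillate by $O(R^{-1/4})$ on $I$, and (\ref{step}) follows.

\medskip
Together with Lemma \ref{flat}, this gives, for $x\ge1$ and $|y|\le1/2\rho$,
\begin{equation}\label{weg}
\PP(\|G(1)\|>x\ell)\le C/x,\qquad|\widetilde p(y)-\widetilde p(0)|\le CR^{-1/2}\ell|y| .
\end{equation}
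Fix $\varepsilon=\min(1,a-1)/100$ and $\delta=\varepsilon/9$. Note that $\ell^{1-a}\le R^{-100\varepsilon}$. An arc is \emph{good} if $\|G_B(1)\|\le\ell_BR_B^\varepsilon$ and $\Gamma_B(1)\le\ell_BR_B^{-5\varepsilon}$.

\begin{proposition}\label{msa}
For $R$ and $\rho$ large enough, $\{1,\dots,m\}$ is good with probability at least $1-R^{-\varepsilon/2}$.
\end{proposition}

\pf Let $R_1$ be large. For $R\in[R_1/300,R_1]$ and large $\rho$, the claim follows from Proposition \ref{init}(ii) and (\ref{weg}). Let $R>R_1$, and assume the claim for arcs of $\lfloor m/200\rfloor$ sites. Cover the cycle by the cores of a bounded number of such arcs.

Consider the two zones whose distances to the midpoint lie in $[0.08m,0.14m]$ and in $[0.17m,0.23m]$. By independence, both contain a bad arc of the covering with probability at most $CR^{-\varepsilon}$. So, outside an event of probability $CR^{-\varepsilon}\le R^{-\varepsilon/2}$, one zone contains only good arcs, $\Omega$ holds and $\|G(1)\|\le\ell R^\varepsilon$. Let $Z$ be the middle third of that zone.

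Take $\mu=1$ and $u=(T-\tau)^{-1}v$, with $v$ a unit vector carried by the exterior. Then $\|u\|\prec\ell R^\varepsilon$. Two successive applications of Lemma \ref{loc}(iii) give $\|1_Zu\|\prec R^{-10\varepsilon}\|u\|$. Let $\chi$ equal $1$ on the inner side of $Z$ and $0$ on the outer side, and vary linearly in the middle half of $Z$. Then $(T-\tau)\chi u=[T,\chi]u$, so
\[
\|1_{\rm core}u\|\prec\ell R^\varepsilon\big(\ell^{-1}\|1_Zu\|+\ell^{-a}\|u\|\big)\prec\ell R^{-8\varepsilon}.
\]
By (\ref{TG}), $\Gamma(1)\le\ell R^{-5\varepsilon}$ when $R_1$ is large.

\begin{proposition}\label{split}
Cut $\{1,\dots,m\}$ into two arcs $B_\pm$ of sizes $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$, and let $H^\oplus=H_{B_+}\oplus H_{B_-}$. For $R$ and $\rho$ large enough,
\[
\|(\ell(H_m-1)-i)^{-1}-(\ell(H^\oplus-1)-i)^{-1}\|\le R^{-3\delta}
\]
outside a union of events whose probabilities sum to at most $R^{-3\delta}$. Each of these events depends on at most $m/2$ gaps.
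\end{proposition}

\pf Let $m_0=\lfloor mR^{-5\varepsilon}\rfloor$ and $\ell_0=m_0/\rho$. Take four arcs of $m_0$ sites: two in the large cycle, centered at the cuts, and one in each half cycle, centered where its ends meet. Assume that they are good and that $\Omega$ holds. By Proposition \ref{msa}, the exceptional events are as stated.

Let $\mu=1+i/\ell$. For these four arcs, the resolvent identity gives $\|G_B(\mu)\|\le\ell_0R^\varepsilon$ and $\Gamma_B(\mu)\le C\ell_0R^{-3\varepsilon}$. Put $T^\oplus=T_{B_+}+T_{B_-}$, $\mathcal{R}=(T-\tau)^{-1}$ and $\mathcal{R}^\oplus=(T^\oplus-\tau)^{-1}$. Both resolvents have norm $\prec\ell$. Let $Z$ be the set of sites within $m_0/20$ of a cut. By Lemma \ref{loc}(iii),
\[
\|1_Z\mathcal{R}\|+\|1_Z\mathcal{R}^\oplus\|\prec\ell R^{-3\varepsilon},
\]
and $\|\mathcal{R}1_Z\|=\|1_Z\mathcal{R}\|$ because $\mathcal{R}$ is complex symmetric.

Let $\chi$ vanish within $m_0/100$ of the cuts, equal $1$ beyond $m_0/50$, and be linear in between. Put $E=\chi T^\oplus-T\chi$. By Lemma \ref{loc}, $\|E\|\prec\ell_0^{-1}$ and $\|E-1_ZE1_Z\|\prec\ell_0^{-a}$. Since
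\[
\mathcal{R}-\mathcal{R}^\oplus=\mathcal{R}(1-\chi)-(1-\chi)\mathcal{R}^\oplus+\mathcal{R}E\mathcal{R}^\oplus,
\]
we get $\|\mathcal{R}-\mathcal{R}^\oplus\|\prec\ell R^{-3\varepsilon}+\ell^2R^{-6\varepsilon}/\ell_0+\ell^2\ell_0^{-a}\prec\ell R^{-\varepsilon}$. Conclude by (\ref{TG}).

\medskip
Fix $\beta,D>0$. An eigenvalue of $H_m$ is \emph{isolated} if, on the logarithmic scale, it is simple and farther than $R^{-\delta}/\ell$ from all others. It is \emph{regular} if moreover its unit eigenvector is within $\beta-R^{-\delta}$ of a vector supported by an interval of $\{1,\dots,m\}$ of at most $D\rho^2$ sites, with entries bounded by $D/\rho$. Both notions depend only on $H^\circ$. Let $\widetilde p_m$ be the density of the regular eigenvalues.

\begin{proposition}\label{reg}
For every $\beta>0$ there is a $D$ such that $p_m(0)-\widetilde p_m(0)\le\beta$ for all $R$ and $\rho$ large enough.
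\end{proposition}

\pf \emph{Close pairs.} We first show that, for $M\ge2$ a power of two,
\begin{equation}\label{min}
\limsup_{R\to\infty}\ \limsup_{\rho\to\infty}\ \E\Big(\NN\big([-\tfrac1{M\ell},\tfrac1{M\ell}]\big)-1\Big)_+\le\frac C{M^2},
\end{equation}
the inner limit being taken as in Proposition \ref{init}. Choose a sequence realizing the left side, with $\rho$ growing so fast that the bounds of Proposition \ref{init}(iii) hold in the limit for $H_m$ and $H_{Mm}$. The counts in (\ref{min}) are then bounded in $L^2$, and we may assume that they converge in law to a variable $Z$.

Apply Proposition \ref{split} $M-1$ times to $H_{Mm}$. For independent copies of $Z$ we obtain $\PP(Z_1+\dots+Z_M\ge k+2)\le C^{k+1}/k!$. Hence $(\E z^Z)^M\le e^{Cz}$ for $z\ge2$. Take $z=M$ and use $z^Z\ge(Z-1)_+(z-1)^2$. This gives (\ref{min}).

\emph{The initial scale.} Choose $M$ large, then $R_1$ large, and let $R\in[R_1,3R_1]$ and $\rho\to\infty$. The number of non-isolated eigenvalues in the middle half of the window in (\ref{min}) is at most $2(\NN-1)_+$. By (\ref{weg}), their density at $0$ is at most $C/M+CR^{-1/2}$. The vector $Sf$ in (\ref{trig}) has entries $O(\langle t\rangle\sqrt{N/m})$, and there are only $m\le3R_1\rho^2$ sites. The shift $t$ is tight and the counts are uniformly integrable. So we can choose $N$, then $D$, such that $\widetilde p_m(0)\ge1/\pi a-\beta/3$ in this range for large $\rho$.

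\emph{Propagation.} It remains to prove that, for $m_\pm=|B_\pm|$,
\begin{equation}\label{prop}
\widetilde p_m(0)\ge\min_\pm\widetilde p_{m_\pm}(0)-CR^{-\delta},
\end{equation}
with $C$ independent of $\beta$ and $D$. Indeed these errors sum to $O(R_1^{-\delta})$, and Proposition \ref{dos} then concludes.

Put $h=R^{-\delta}$. Let $\mathcal{A}_\pm$ be the event that $H_{B_\pm}$ has a regular eigenvalue with logarithm in $[-h/4\ell,h/4\ell]$, while $H_{B_\mp}$ has no eigenvalue with logarithm in $[-3h/\ell,3h/\ell]$. These two events are disjoint. The isolation radius of a half exceeds $1.9h/\ell$, so there is at most one such regular eigenvalue. By independence, Proposition \ref{dos} and (\ref{weg}),
\[
\PP(\mathcal{A}_+)+\PP(\mathcal{A}_-)\ge\frac h2\Big(\min_\pm\widetilde p_{m_\pm}(0)-Ch\Big).
\]
Suppose that one of them occurs together with the conclusion of Proposition \ref{split}. Then $H_m$ has an isolated eigenvalue within $Ch^3/\ell$ of that of the half, and the eigenvectors differ by $O(h^2)$. This is less than $R_{B_\pm}^{-\delta}-R^{-\delta}$, so the eigenvalue is regular. Therefore
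\[
(h/2+Ch^3)\big(\widetilde p_m(0)+CR^{-1/2}\big)\ge\PP(\mathcal{A}_+)+\PP(\mathcal{A}_-)-h^3,
\]
which gives (\ref{prop}).

\medskip
\noindent\textbf{Proof of Theorems \ref{T2} and \ref{T3} : }Take $m=n$ and $\rho=n/2\pi j$, so that $R,\rho\to\infty$. Let $\PP^\circ$ be the law of the gaps given $\sum\gamma_b=m$. Under $\PP^\circ$, $H_m=H^\circ$. Fix $\eta\in(0,1/2]$ and a set of $(1-\eta+o(1))m$ gaps. Their density under $\PP^\circ$ with respect to $\PP$ is a ratio of gamma densities. It is a function of $s=m^{-1/2}\sum(\gamma_b-1)$, the sum being over this set, and it converges uniformly to
\begin{equation}\label{dens}
\eta^{-1/2}\exp(-s^2/2\eta).
\end{equation}
In particular $\PP^\circ\le C\PP$ on events which depend on at most $m/2$ gaps.

Halve the cycle $k$ times, where $M=2^k\asymp R^{3\delta/2}$. This produces arcs $B_1,\dots,B_M$. The exceptional events of Proposition \ref{split} have total probability at most $CM^{1+3\delta}R^{-3\delta}\to0$, under $\PP^\circ$ as well. Moving the spectral parameter from $1+i/\ell_B$ to $1+i/\ell$ multiplies a difference of resolvents by at most $(\ell/\ell_B)^2$. Summing over the $k$ levels, with $\PP^\circ$-probability tending to one,
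\begin{equation}\label{final}
\Big\|(\ell(H_m-1)-i)^{-1}-\bigoplus_{l\le M}(\ell(H_{B_l}-1)-i)^{-1}\Big\|\le CM^{1+3\delta}R^{-3\delta}.
\end{equation}

Let $\Lambda_l$ be the point process of the numbers $\ell\log\mu$, for $\mu$ in the spectrum of $H_{B_l}$. Under $\PP$ these processes are independent. For a bounded interval $I$, Proposition \ref{dos} and (\ref{weg}) give $\E\Lambda_l(I)=(1+o(1))|I|/\pi aM$. Since $MR^{-\delta}\to\infty$, two points of $\Lambda_l$ in $I$ cannot be isolated. Proposition \ref{reg}, in which $\beta$ is arbitrary, yields
\[
\sum_l\E\big[\Lambda_l(I)1_{\{\Lambda_l(I)\ge2\}}\big]\to0 .
\]
Hence, for $f\ge0$ continuous with compact support, uniformly in $l$,
\[
\E e^{-\Lambda_l(f)}=1-\frac1{\pi aM}\int(1-e^{-f})+o(1/M).
\]
Put $s_l=m^{-1/2}\sum_{b\in B_l}(\gamma_b-1)$. By H\"older's inequality with exponents $4$ and $4/3$,
\[
\E\big|(e^{ixs_l}-1)(1-e^{-\Lambda_l(f)})\big|=O(M^{-5/4}).
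\]
Multiply the joint transforms over $l\le(1-\eta)M$. Under $\PP$, the pair $(\sum\Lambda_l,\sum s_l)$ converges to a Poisson process of intensity $(1-\eta)/\pi a$ and an \emph{independent} Gaussian variable. By (\ref{dens}), this partial sum of the $\Lambda_l$ has the same Poisson limit under $\PP^\circ$. The other arcs put a point in $I$ with $\PP^\circ$-probability at most $C\eta|I|$.

Let $\eta\to0$ and use (\ref{final}). The numbers $\ell\log\mu$ for $H^\circ$ converge to a Poisson process of intensity $1/\pi a$. Since $\ell\log\mu=2\pi a(\widehat\omega-j)+o(1)$ on bounded sets, Theorem \ref{T2} follows.

The limit is a simple process, so the inverse of the smallest gap in a bounded window is tight. By (\ref{final}) and Lemma \ref{red}, each eigenvector of $K_n$ with $|\widehat\omega-j|\le t_0$ is then within $o_{\PP}(1)$ of an eigenvector of some $H_{B_l}$. By Proposition \ref{reg} and (\ref{weg}), the $\PP^\circ$-expected number of irregular eigenvalues of the arcs in a slightly larger window is at most $C(1+t_0)\beta$. A regular eigenvector has the form required in Theorem \ref{T3}, because $\rho=n/2\pi j$. As $\beta$ is arbitrary, the proof is complete.

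\end{document}
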